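# On Hankel determinants and the irrationality of $p$-adic zeta values

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Hankel determinants whose moments are Volkenborn integrals of rational functions with poles outside $\mathbb Z_p$. A rational linear relation between $p$-adic zeta values makes these moments rational, and we estimate the determinants at every place of $\mathbb Q$. The finite places are handled through residue classes and sums of rank one matrices, the archimedean place through Wilson polynomials. We deduce that $1,\zeta_2(3),\zeta_2(5)$ are linearly independent over $\mathbb Q$, and that each of $\zeta_2(7)$, $\zeta_3(5)$, $\zeta_5(3)$ is irrational.

**Contents.** 1. Introduction. 2. Moments and Hankel determinants. 3. Divisibility of the determinants. 4. The archimedean place. 5. Proof of irrationality.

## 1. Introduction

The Kubota–Leopoldt zeta function attaches to each prime $p$ and each odd $j\ge3$ a $p$-adic number $\zeta_p(j)=L_p(j,\omega^{1-j})$. Calegari [Cal] proved that $\zeta_2(3)$ and $\zeta_3(3)$ are irrational, and Beukers [Beu] gave a second proof by Padé approximation. The irrationality of $\zeta_2(5)$ is due to Calegari, Dimitrov and Tang [CDT], with another proof by Lai, Sprang and Zudilin [LSZ]. To our knowledge these are the only individual odd values whose irrationality is established. (We recall an unrefereed manuscript of C. D. Long claiming further individual values by holonomy methods. We have not been able to consult it, and nothing below depends on it.)

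Other results give one irrational number in a finite list: among $\zeta_2(7),\zeta_2(9),\zeta_2(11),\zeta_2(13)$ in [Lai], and for each $p\ge5$ in [LLS]. Kawashima and Poëls [KP] recently asked whether $1,\zeta_p(3),\zeta_p(5)$ are linearly independent over $\mathbb Q$ for $p=2,3$.

We prove here (Theorem 5.1) that

> $1,\ \zeta_2(3),\ \zeta_2(5)$ are linearly independent over $\mathbb Q$, and $\zeta_2(7)$, $\zeta_3(5)$, $\zeta_5(3)$ are irrational.

This answers the question of [KP] for $p=2$ and gives an individual irrational value for a prime $p\ge5$. For $p=3$ we obtain only the irrationality of $\zeta_3(5)$, and the linear independence remains open.

Our method is a $p$-adic form of the determinant method of Fauzan [Fau] for the real number $\zeta(5)$; see also [Zud] and [Dav]. We take from it the use of a weight with many simple poles and a block of multiple zeros, and the analysis of valuations by residue classes. The non-vanishing argument adapts that of Fischler, Lai, Sprang and Zudilin [FLSZ, §5], to which [Dav, §2.5] is related. In our setting the smallness comes from the prime $p$. At the archimedean place the functional acquires a point mass at every pole, and we control these masses with Wilson polynomials. For $p=5$ we also add a dilated copy of the functional, which makes all four classes of poles in $\frac15\mathbb Z\setminus\mathbb Z$ available.

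In §2 we construct the moments and show that enough Hankel determinants are non-zero (Proposition 2.2). In §3 we bound their valuations, first at the small primes (Corollary 3.4) and then at the large ones (Corollary 3.7). Their absolute value is bounded in §4 (Proposition 4.2), and §5 compares the estimates through the product formula.

## 2. Moments and Hankel determinants

### 2.1. Volkenborn integrals

For $g\in\mathbb Q(x)$ without poles in $\mathbb Z_p$, let $\int g$ denote its Volkenborn integral over $\mathbb Z_p$. We use the following standard facts ([Rob, Ch. V], [Coh, Ch. 11]):

$$\int x^k=B_k,\qquad \int\binom xk=\frac{(-1)^k}{k+1},\qquad \zeta_p(j)=\frac1{j-1}\int_{\mathbb Z_p^\times}x^{1-j},$$

$$\int g(x+1)=\int g(-x)=\int g+g'(0),\qquad \int g=\frac1b\sum_{r=0}^{b-1}\int g(r+bx).\tag{2.1}$$

Power series of radius of convergence $>1$ may be integrated termwise. For odd $j\ge3$ and $y\in\mathbb Q\setminus\mathbb Z_p$ put

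$$\mathcal L_j(g)=\frac1{(j-1)!}\int g^{(j-2)},\qquad F_j(y)=\mathcal L_j\Big(\frac1{y-x}\Big)=\frac1{j-1}\int(x-y)^{1-j}.$$

Let $y_0$ be the point of $(-1,0)$ congruent to $y$ modulo $1$. We say that $h$ lies *between $0$ and $y$* if $0\le h<y$ or $y<h<0$.

**Lemma 2.1.** *(i) One has $F_j(-1-y)=F_j(y)$ and*

$$F_j(y)=F_j(y_0)-\sum_{h\in\mathbb Z\text{ between }0\text{ and }y}|y-h|^{-j}.\tag{2.2}$$

*(ii) If $b>1$ is a power of $p$, then $\sum_{0<r<b,\ p\nmid r}F_j(-r/b)=b^j\zeta_p(j)$.*

*(iii) For every prime $\ell$ one has $|\mathcal L_j\binom xk|_\ell\le (j-1)!\,(k+1)^{j-1}$.*

*(iv) If $\ell>j$, then $v_\ell(\mathcal L_j(x^k))\ge-1$, and $\mathcal L_j(x^k)$ is $\ell$-integral for $k<(j-1)(\ell-1)$.*

*Proof.* (i) By (2.1) one has the reflection formula and $F_j(y)=F_j(y-1)-y^{-j}$. Iterating the latter gives (2.2).

(ii) Split $\mathbb Z_p^\times$ into classes modulo $b$.

(iii) Apply $j-2$ times the identity $\frac d{dx}\binom xk=\sum_{b=1}^k\frac{(-1)^{b-1}}b\binom x{k-b}$, and integrate.

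(iv) One has $(j-1)!\,\mathcal L_j(x^k)=k(k-1)\cdots(k-j+3)B_{k-j+2}$. By von Staudt–Clausen, the Bernoulli number has at most a simple pole at $\ell$, and only if $k-j+2=t(\ell-1)$ with $t\ge1$. If $t\le j-2$, one of the factors in front equals $t\ell$. ∎

### 2.2. Four moment problems

We argue by contradiction and treat four cases together. In each case **we assume that the number in the third column is rational**. In case A, $\alpha$ and $\beta$ are rational and not both zero.

| Case | $p$ | Assumed rational | $F(y)$ | $U$ | $s$ | $s'$ | $a$ | $\nu$ | $\tau$ |
|---|---|---|---|---|---|---|---|---|---|
| A | 2 | $\alpha\zeta_2(3)+\beta\zeta_2(5)$ | $4^{-3}\alpha F_3(y)+4^{-5}\beta F_5(y)$ | $\frac14,\frac34$ | 5 | 3 | 6 | 4 | 1 |
| B | 3 | $\zeta_3(5)$ | $F_5(y)$ | $\frac13,\frac23$ | 5 | 5 | 6 | 4 | 1 |
| C | 2 | $\zeta_2(7)$ | $F_7(y)$ | $\frac14,\frac12,\frac34$ | 7 | 7 | 7 | $\frac{15}2$ | 1 |
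| D | 5 | $\zeta_5(3)$ | $F_3(y)+F_3(2y)$ | $\frac15,\frac25,\frac35,\frac45$ | 3 | 3 | 0 | 8 | 2 |

Write $F(y)=\sum\lambda_{j,d}F_j(dy)$, where $s'\le j\le s$ and $d\in\{1,2\}$, and put

$$\mathcal L(g)=\sum\lambda_{j,d}\,\mathcal L_j\big(d^{-1}g(x/d)\big).$$

Then $\mathcal L(1/(y-x))=F(y)$. By Lemma 2.1 (i), (ii), $F(y)$ is rational for all $y\in U+\mathbb Z$. In case D this holds because, up to reflection, the pair $y_0,(2y)_0$ is always $-\frac15,-\frac25$. We call *nodes* the elements of $\mathbb Z$ in cases A, B, C, and those of $\frac12\mathbb Z$ in case D.

Let $R$ be a large multiple of $4$, and put $Z=R/4$ and $\rho=|U|$. The *poles* are the $K=2\rho R$ points of $(U+\mathbb Z)\cap[-R,R]$. Define

$$N(x)=\prod_{h=-Z}^{Z}(x-h)^a,\qquad D(x)=\prod_{y\text{ pole}}(x-y),\qquad W=N/D,$$

$$\Delta_n=\det\big(\mathcal L(x^{i+j}W)\big)_{0\le i,j<n}.$$

Partial fractions show that $\Delta_n\in\mathbb Q$. One has $\deg W=\delta R+O(1)$ with $\delta=a/2-2\rho$. We set $\kappa=\nu(\nu+\delta)$, which equals $12,\ 12,\ \frac{75}2,\ 0$ in the four cases.

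Implied constants may depend on the assumed rational numbers, but not on $R$ or on the prime $\ell$. We write $x_+=\max(x,0)$.

### 2.3. Non-vanishing

**Proposition 2.2.** *There is a constant $C$, independent of $R$, such that any $C$ consecutive positive integers contain an $n$ with $\Delta_n\ne0$.*

*Proof.* Suppose that $\Delta_m\ne0$, with the convention $\Delta_0=1$. Let $Q$ be the monic polynomial of degree $m$ with $\mathcal L(x^iQW)=0$ for $i<m$. Let $t\in[m,\infty]$ be the first index $i$ for which this value is non-zero. If $t$ is finite, consider the basis $1,\dots,x^{m-1},Q,xQ,\dots,x^{t-m}Q$. Its Gram matrix is block diagonal, and the second block is anti-triangular with non-zero anti-diagonal. Hence $\Delta_{t+1}\neq0$. It is therefore enough to prove that $t<m+2s+a+\rho$.

We work with formal Laurent series in $1/z$ and put $S(z)=\mathcal L(W(x)/(z-x))$. Write $W(z+1)/W(z)=B(z)/A(z)$ with polynomials of degree at most $a+\rho$. By (2.1), $\mathcal L(g(x+1))-\mathcal L(g)$ is a fixed combination of derivatives of $g$ of order $<s$ at $0$ and $\frac12$. Take $g=A(x-1)W(x)/(z+1-x)$. Modulo polynomials in $z$,

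$$\mathcal L(g)=A(z)S(z+1),\qquad \mathcal L(g(x+1))=B(z)S(z).$$

Thus, with $E=(z+1)^s(2z+1)^s$, the series $E(z)\big(A(z)S(z+1)-B(z)S(z)\big)$ is a polynomial.

Let $\Theta=O(z^{-t-1})$ be $QS$ minus its polynomial part. Then

$$E(z)\big(A(z)Q(z)\Theta(z+1)-B(z)Q(z+1)\Theta(z)\big)$$

is a polynomial, and it is $O(z^{2s+a+\rho+m-t-1})$. If $t\ge m+2s+a+\rho$, it vanishes. The series $\Theta/(QW)$ is then invariant under $z\mapsto z+1$, hence constant, and $S$ is rational.

The series $F(z)=\mathcal L(1/(z-x))$ is then rational too, because $WF-S=\mathcal L\big(\frac{W(z)-W(x)}{z-x}\big)$ is rational in $z$. But

$$F(z+1)-F(z)=-\sum\lambda_{j,d}\sum_{i=1}^d(dz+i)^{-j}$$

has exactly one pole in $\mathbb Z$. For a rational function $F$, this difference has either no pole or at least two poles in $\mathbb Z$. ∎

From now on we fix $n\in[\nu R,\nu R+C]$ with $\Delta:=\Delta_n\neq0$. Note that $n(n+\deg W)=\kappa R^2+O(R)$.

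## 3. Divisibility of the determinants

The determinant can be computed in any basis of monic polynomials of degrees $0,\dots,n-1$. We adapt the basis to the prime under consideration.

### 3.1. The prime $p$ and the small primes

Put

$$G=\frac{2\rho\log p}{p-1}+2\sum_{u\in U}\log|u|_p.$$

In the four cases $G$ equals $12\log2,\ 6\log3,\ 16\log2,\ 10\log5$.

**Proposition 3.1.** *The following bounds hold up to an error $O(R\log R)$.*

*(i) $v_p(\Delta)\log p\ge\big(\frac{\kappa\log p}{p-1}+G\nu\big)R^2$.*

*(ii) For $\ell\le R$ and $\ell\ne p$, one has $v_\ell(\Delta)\log\ell\ge\frac{\kappa\log\ell}{\ell-1}R^2$, except for $\ell=2$ in case D.*

*(iii) In case D, $v_2(\Delta)\log2\ge-16R^2\log2$.*

*Proof.* Passing from a monic basis to the basis $\binom xi$ extracts the factor $\prod_{i<n} i!^2$. Its valuation at $\ell\le R$ is $n^2/(\ell-1)+O(R\log_\ell R)$. Also, $N/(2Z+1)!^a$ is integer-valued.

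(i) Expand $1/D=D(0)^{-1}\sum b_kx^k$, where $|b_k|_p\le p^{-k}$. Lemma 2.1 (iii), applied termwise, gives

$$\Big|\mathcal L\Big(\binom xi\binom xjW\Big)\Big|_p\le R^{O(1)}\,p^{-\deg N/(p-1)}\,|D(0)|_p^{-1}.$$

Since $\log|D(0)|_p=2R\sum_u\log|u|_p$ and $\deg N=\deg W+2\rho R$, the claim follows.

(ii) Let $f=P/D$ with $\deg P=O(R)$, and write $f=q+\sum_yc_y/(x-y)$ with $q$ a polynomial. Suppose that $M$ bounds all $|c_y|_\ell$, as well as $|f(h)|_\ell$ at the nodes $h\in[0,\deg P]$. We claim that

$$|\mathcal L(f)|_\ell\le MR^{O(1)}.\tag{3.1}$$

Indeed, $|q(h)|_\ell\le MR^{O(1)}$ at these nodes. The same bound then holds for the coefficients of $q(x/d)$ in the basis $\binom xk$, and Lemma 2.1 (iii) controls $\mathcal L(q)$. Finally, $|F(y)|_\ell\le R^{O(1)}$ by (2.2). This proves (3.1).

Now take $f=\binom xi\binom xjW$. The poles form $\rho$ progressions of difference $1$. Counting multiples of the powers of $\ell$ in each of them shows that $v_\ell(D'(y))$ and $v_\ell(D(h))$ are at most $K/(\ell-1)+O(\log_\ell R)$. So we may take $M=R^{O(1)}\ell^{-\deg W/(\ell-1)}$, which gives (ii).

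(iii) Put $e_i=\binom xi$ for $i\le K/2$, and $e_i=\binom x{K/2}\binom{2x}{i-K/2}$ for $i>K/2$. On $\mathbb Z_2$ one has $|e_i|_2\le1$. On $\frac12+\mathbb Z_2$ one has $|e_i|_2\le2^K$ and $|D|_2=2^K$. Hence (3.1) applies to $e_ie_j/D$ with $M=2^KR^{O(1)}$. The leading coefficient of $e_i$ has valuation $-\min(i,K/2)+O(\log R)$. Since $n=K+O(1)$, we obtain

$$v_2(\Delta)\ge-K^2+\tfrac34K^2-O(R\log R),$$

and $K=8R$. ∎

### 3.2. Primes comparable with $R$

Fix $\varepsilon>0$. Let $\ell>\varepsilon R$, with $R$ large in terms of $\varepsilon$. For $0\le r<\ell$, let $k_r$ be the number of poles congruent to $r$ modulo $\ell$. Let $z_r$ be the corresponding number of zeros of $N$, counted with multiplicity, and put $w_r=z_r-k_r$.

All non-zero differences between poles and nodes in $[-R,R]$ have valuation at most $1$. So for a pole $y\equiv r$ one has

$$v_\ell(D'(y))=k_r-1,\qquad v_\ell(N(y))=z_r,\qquad v_\ell(F(y))\ge-s.\tag{3.2}$$

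Let $\operatorname{ord}_rf$ be the Gauss valuation of $f(r+\ell x)$. For an $\ell$-integral $y$, $\operatorname{ord}_r(x-y)$ equals $1$ if $y\equiv r$ and $0$ otherwise.

**Lemma 3.2.** *Let $f=P/D$, where $P$ has $\ell$-integral coefficients. Suppose that $\operatorname{ord}_rf\ge\mu$ for all $r$, with $\mu\le\ell-2$. Then $v_\ell(\mathcal L(f))\ge\mu+1-s$.*

*Proof.* Write $f=q+\sum c_y/(x-y)$. For $y\equiv r$ one has $v_\ell(P(y))\ge\mu+k_r$, so $v_\ell(c_y)\ge\mu+1$. By (3.2), the polar terms satisfy the required bound.

It also follows that $\operatorname{ord}_rq\ge\mu$ for all $r$. As $q$ has $\ell$-integral coefficients, the coefficient of $x^k$ in $q(r+\ell x)$ has valuation at least $\max(\mu,k)$. By Lemma 2.1 (iv), $v_\ell(\mathcal L_j(q(r+\ell x)))\ge\mu$. Now (2.1) gives

$$\mathcal L_j(q)=\ell^{1-j}\sum_r\mathcal L_j(q(r+\ell x)).$$

The same argument applies to $q(x/2)$. ∎

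**Proposition 3.3.** *For $\ell>\varepsilon R$ one has*

$$v_\ell(\Delta)\ge\frac{n(n+\deg W)}{\ell}-sn-\frac{(a+\rho)^2}{16}\,\ell .$$

*Proof.* We choose a Newton basis greedily, as in Bhargava's orderings [Bha]. Start from $e_0=1$. Given $e_i$, let $m_r(i)$ be the multiplicity of its root $r$, and put $\sigma_i=\min_r(2m_r(i)+w_r)$. Set $e_{i+1}=(x-r)e_i$ for some $r$ attaining this minimum.

The minimum is at most the average, so $\sigma_i=O(1/\varepsilon)$. Moreover $\operatorname{ord}_r(e_ie_jW)\ge(\sigma_i+\sigma_j)/2$ for all $r$. With $m_r=m_r(n)$, Lemma 3.2 gives

$$v_\ell(\Delta)\ge\sum_{i<n}(\sigma_i+1-s)=\sum_r(m_r^2+m_rw_r)-sn .$$

Here $\sum m_r=n$ and $\sum w_r=\deg W$. Completing the square and using Cauchy–Schwarz,

$$\sum_r(m_r^2+m_rw_r)\ge\frac{n(n+\deg W)}\ell-\frac14\sum_r\Big(w_r-\frac{\deg W}\ell\Big)^2 .$$

A finite progression of difference $1$ meets the classes modulo $\ell$ in numbers differing by at most $1$. Hence the $w_r$ lie in an interval of length $a+\rho$, and the last sum is at most $\ell(a+\rho)^2/4$. ∎

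Put $T=16\log2$ in case D and $T=0$ otherwise. Let $\gamma$ be Euler's constant.

**Corollary 3.4.** *As $R\to\infty$,*

$$R^{-2}\sum_{\ell\le\tau R}v_\ell(\Delta)\log\ell\ \ge\ \kappa(\log R-\gamma)+G\nu-s\nu\tau-\frac{(a+\rho)^2\tau^2}{32}-T-o(1).$$

*Proof.* Use Proposition 3.1 for $\ell\le\varepsilon R$. By Chebyshev's bound the total error is $O(\varepsilon R^2)$. Use Proposition 3.3 for the remaining primes. Then apply the prime number theorem together with its consequence

$$\sum_{\ell\le X}\frac{\log\ell}{\ell-1}=\log X-\gamma+o(1).$$

Note that $\kappa\log\tau=0$ in all four cases. Finally let $\varepsilon\to0$. ∎

### 3.3. Large primes and rank one matrices

Let now $\ell>\tau R$. Call a pole $y$ *outer* if some node between $0$ and $y$ is congruent to $y$ modulo $\ell$, and *inner* otherwise. Write $k_r=o_r+i_r$ for the numbers of outer and inner poles in the class $r$.

In cases A, B, C, the nodes of the class $r$ are the points of $r+\ell\mathbb Z$. Multiplication by $\ell$ permutes $U$ modulo $1$, so the poles of this class are the following points, as far as they lie in $[-R,R]$:

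$$r-u\ell\ \ \text{(inner)},\qquad r+u\ell\ \text{ and }\ r-\ell-u\ell\ \ \text{(outer)},\qquad u\in U.\tag{3.3}$$

In case D the nodes of a class are spaced by $\ell/2$, and each gap between them contains two points of $U+\mathbb Z$ of that class. Thus $i_r\le3$ in case C, and $i_r\le2$ in the other cases.

The second part of the next lemma is an analogue of the reflection congruence in [Dav, Lemma 2.4].

**Lemma 3.5.** *(i) If $y$ is inner, then $F(y)$ is $\ell$-integral.*

*(ii) In cases A, B, D, congruent inner poles $y,y'$ satisfy $F(y)\equiv F(y')\pmod\ell$.*

*Proof.* (i) follows from (2.2).

(ii) For $x\in\mathbb F_\ell$, represented in $\{0,\dots,\ell-1\}$, put $\Psi_j(x)=\sum_{i=1}^xi^{-j}\in\mathbb F_\ell$. One has $\Psi_j(x)-\Psi_j(x-1)=x^{-j}$ for $x\ne0$. Since $j$ is odd, one also has $\Psi_j(-1-x)=\Psi_j(x)$. For an inner pole, (2.2) gives

$$F(y)\equiv\sum\lambda_{j,d}F_j((dy)_0)+\sum\lambda_{j,d}\Psi_j((dy)_0)-\sum\lambda_{j,d}\Psi_j(dy).$$

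By the reflection symmetries of $F_j$ and $\Psi_j$, the first two sums do not depend on $y$ in cases A, B, D. The third depends only on $y$ modulo $\ell$. ∎

**Proposition 3.6.** *Put $\theta_r=(i_r-1-o_r)_+$ in case C, and $\theta_r=0$ otherwise. For $\ell>\tau R$ one has*

$$-v_\ell(\Delta)\le\big(2n+\deg W-(s'-1)(\ell-1)\big)_++\sum_r\big(o_r(s+i_r-z_r)+\theta_r\big).\tag{3.4}$$

*Proof.* In each class let $c_r$ be the value of $F$ at one inner pole, or $0$ if there is none. Let $q_k$ be the polynomial part of $x^kW$. The Hankel matrix is $H_1+H_2+H_3$, where

$$(H_1)_{ij}=\mathcal L(q_{i+j}),\qquad (H_2)_{ij}=-\sum_rc_r\sum_{y\equiv r}\operatorname{Res}_y(x^{i+j}W),\qquad (H_3)_{ij}=\sum_yb_y\,y^iy^j,$$

and $b_y=(c_r-F(y))\operatorname{Res}_yW$ for $y\equiv r$.

The matrix $H_2$ is $\ell$-integral. Indeed, each sum of residues is a divided difference, at points of $r+\ell\mathbb Z_\ell$, of a power series in $x-r$ with $\ell$-integral coefficients.

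The polynomial $q_k$ has $\ell$-integral coefficients and degree at most $k+\deg W$. By Lemma 2.1 (iv), the entries of $H_1$ have valuation $\ge-1$, and the number of its non-integral rows is at most the first term of (3.4). So this term bounds the loss of valuation in every minor of $H_1+H_2$. It remains to show that the sum over $r$ in (3.4) bounds the loss in every minor of $H_3$.

The matrix $H_3$ is a sum of rank one matrices. By Cauchy–Binet, each of its minors is an $\ell$-integral combination of the numbers

$$\prod_{y\in Y}b_y\prod_{\substack{y,y'\in Y\\ y<y'}}(y-y')^2,$$

where $Y$ runs through sets of poles. We can treat each class separately, and we drop the index $r$.

By (3.2), $-v_\ell(b_y)\le s+k-1-z$ for an outer pole. By Lemma 3.5, the bound for an inner pole is $k-1-z$ in case C and $k-2-z$ otherwise. Adding a pole to $m$ poles of the same class gains $2m$ from the Vandermonde factor. For a given number of poles, the loss is largest when the outer ones are taken first. The loss in the class is thus at most

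$$\sum_{0\le m<o}(s+k-1-z-2m)_++\sum_{o\le m<k}(k-1-\chi-z-2m)_+,$$

with $\chi=0$ in case C and $\chi=1$ otherwise. By the bounds on $i$, the second sum is at most $\theta$.

The first sum equals $o(s+i-z)$ provided that $o\le s+i-z+1$. We check this inequality.

- If $z=0$, it follows from $o\le k\le2\rho/\tau\le s+1$.
- If $z\ne0$, we are in case A, B or C, with $z=a\le s+1$, and the class contains an integer $h$ with $|h|\le Z$. Suppose $h\ge0$, the other case being symmetric. Since $h-\frac54\ell<-R$, every outer pole has the form $h+u\ell$. Then $h-u\ell$ is an inner pole, so $o\le i$. ∎

### 3.4. Summation over the large primes

**Corollary 3.7.** *One has $\sum_{\ell>\tau R}v_\ell(\Delta)\log\ell\ge-(\mathcal P+\mathcal Q+o(1))R^2$, where*

| | A | B | C | D |
|---|---|---|---|---|
| $\mathcal P$ | $7$ | $\frac{67}{16}$ | $\frac{1709}{120}+\frac{49}5$ | $\frac{265}6$ |
| $\mathcal Q$ | $\frac{25}4$ | $\frac98$ | $\frac{169}{48}$ | $4$ |

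*Proof.* The right side of (3.4) vanishes once $\ell/R$ exceeds a constant. Up to $O(1)$, we shall bound it by $R$ times a continuous function of $t=\ell/R$. By the prime number theorem, it then suffices to integrate this function over $t>\tau$.

The first term of (3.4) gives

$$\mathcal Q=\frac{(2\nu+\delta-(s'-1)\tau)^2}{2(s'-1)}.$$

*Cases A, B, C.* We use (3.3), with $\xi=r/R$. The positive outer pole $r+u\ell$ is present when $0\le\xi\le1-ut$. In its class, the inner pole $r-v\ell$ is present when $\xi\ge vt-1$, and $z_r=a$ when $\xi\le\frac14$. The negative outer poles contribute the same amount by symmetry. The required integrals are

$$2\int_1^\infty(1-ut)_+\,dt=\frac{(1-u)^2}u,\qquad 2\int_1^\infty\min\big(\tfrac14,(1-ut)_+\big)\,dt=\frac7{16u}-\frac12,$$

$$2\int_1^\infty\min\big((1-ut)_+,(vt-1)_+\big)\,dt=\frac{(v-u)_+^2}{uv(u+v)}.$$

The last one accounts for the absent inner poles. So $\sum_r o_r(s+i_r-z_r)$ contributes

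$$\sum_{u\in U}\Big((s+\rho)\frac{(1-u)^2}u-a\Big(\frac7{16u}-\frac12\Big)\Big)-\sum_{\substack{u,v\in U\\u<v}}\frac{(v-u)^2}{uv(u+v)}.$$

In the three cases this equals

$$\tfrac{49}3-8-\tfrac43=7,\qquad \tfrac{21}2-\tfrac{93}{16}-\tfrac12=\tfrac{67}{16},\qquad \tfrac{85}3-\tfrac{287}{24}-\tfrac{32}{15}=\tfrac{1709}{120}.$$

In case C we must add the contribution of

$$\theta_r=\mathbf 1_{\{i_r\ge2,\ o_r=0\}}+\mathbf 1_{\{i_r=3,\ o_r\le1\}}.$$

Put $\lambda=t/4$. By symmetry we may restrict to $0\le\xi\le2\lambda$ and double the result. The two conditions imply, respectively,

$$\max(2\lambda-1,1-\lambda)\le\xi\le\min(2\lambda,1+\lambda),\qquad \max(3\lambda-1,1-2\lambda)\le\xi\le2\lambda .$$

These regions of the $(\lambda,\xi)$-plane have areas $1$ and $\frac9{40}$. The contribution is at most $2\cdot4\cdot\frac{49}{40}=\frac{49}5$.

*Case D.* For a positive pole $y$, the nearest congruent node to its left is $y-u\ell$ with $u\in\{\frac1{10},\frac2{10},\frac3{10},\frac4{10}\}$. Each value of $u$ corresponds to one class of $y$ modulo $1$. Hence there are $2R\sum_u(1-ut)_++O(1)$ outer poles, and each contributes at most $s+2=5$. Integration over $t>2$ gives $5\sum_u(1-2u)^2/u=\frac{265}6$. ∎

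## 4. The archimedean place

### 4.1. A positive norm

The functional $\mathcal L$ is not positive, but it is dominated by a positive one. For a polynomial $P$ put

$$\|P\|^2=\int_{\mathbb R}\big|(P^2W)(-\tfrac18+it)\big|\,e^{-2\pi|t|}\,dt+\sum_{y\text{ pole}}\big|P(y)^2\operatorname{Res}_yW\big|.$$

**Lemma 4.1.** *Let $(e_i)$ be a basis of the real polynomials of degree $<n$, and let $\mathfrak d$ be its determinant in the monomial basis. Then*

$$|\Delta|\le e^{O(R\log R)}\,\mathfrak d^{-2}\prod_i\|e_i\|^2.$$

*Proof.* For a polynomial $g$ and $0<c<1$ one has the classical formula

$$\int g=\frac1{2\pi i}\int_{\operatorname{Re}x=-c}g(x)\frac{\pi^2\,dx}{\sin^2\pi x}.$$

Integrating by parts, we see that $\mathcal L$ agrees on polynomials with a functional

$$\mathcal L^\infty(g)=\int_{\mathbb R}g(-\tfrac18+it)\,\varpi(t)\,dt,\qquad\varpi(t)=O(e^{-2\pi|t|}).$$

The numbers $\mathcal L^\infty(1/(x-y))$ are bounded, and so are the rational numbers $F(y)$, by (2.2). Therefore

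$$\mathcal L(f)=\mathcal L^\infty(f)+\sum_y\epsilon_y\operatorname{Res}_yf$$

for $f\in D^{-1}\mathbb Q[x]$, with $\epsilon_y=O(1)$ independent of $f$. We extend this identity $\mathbb R$-linearly. Cauchy–Schwarz gives $|\mathcal L(PQW)|\ll\|P\|\,\|Q\|$, and it remains to expand the determinant. ∎

### 4.2. Wilson polynomials

Let $A_1,\dots,A_4$ be positive integers with sum $\Sigma$. The Wilson polynomials [KLS, §9.1] are the polynomials in $t^2$ orthogonal on $(0,\infty)$ for the weight

$$\frac1{2\pi}\Big|\frac{\Gamma(A_1+it)\cdots\Gamma(A_4+it)}{\Gamma(2it)}\Big|^2 .$$

The monic one of degree $j$ has positive zeros. Its squared norm $h_j$ and its absolute value $\pi_j$ at $t^2=-A_4^2$ are

$$h_j=\frac{j!\,\Gamma(j+\Sigma-1)\prod_{b<c}\Gamma(j+A_b+A_c)}{\Gamma(2j+\Sigma-1)\,\Gamma(2j+\Sigma)},\qquad \pi_j=\frac{\prod_{b=1}^3(A_b+A_4)_j}{(j+\Sigma-1)_j}.\tag{4.1}$$

Put $\Pi_A(t)=\prod_{m=1}^{A-1}(m^2+t^2)$. Up to bounded factors, the weight equals

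$$t^2(1+t)^3e^{-2\pi t}\prod_b\Pi_{A_b}(t).\tag{4.2}$$

We use the functions $\Lambda(u)=u\log u-u$ and $\Lambda_2(u)=\int_0^u\Lambda=\frac12u^2\log u-\frac34u^2$.

**Proposition 4.2.** *One has $\log|\Delta|\le\kappa R^2\log R+\mathcal AR^2+O(R\log R)$, with*

$$\mathcal A=-9.211\ \text{ in cases A, B},\qquad \mathcal A=-23.473\ \text{ in case C},\qquad \mathcal A=12.312\ \text{ in case D}.$$

*Proof in cases A, B, C.* Here $a=\rho+4$. Call a pole *near* if $|y|<Z$ and *far* otherwise, and factor $D=D_0D_1$ accordingly, with $D_0$ carrying the near poles. Then $m:=n-\deg D_1=2kR+O(1)$, where $k=\frac12$ in cases A, B and $k=\frac32$ in case C.

*The weight on the line.* Comparing each progression of zeros or poles with the integers gives

$$\big|(WD_1^2)(-\tfrac18+it)\big|\le(R+|t|)^{O(1)}\,\Pi_R(t)^\rho\,\Pi_Z(t)^{4-\rho}.$$

We take $\rho$ of the Wilson parameters equal to $R$ and the other $4-\rho$, including $A_4$, equal to $Z$. We then increase $A_1$ by a large constant, so that (4.2) absorbs any fixed power of $R+|t|$ that occurs. This changes (4.1) only by factors $R^{O(1)}$.

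The zero of (4.2) at $t=0$ also costs only $R^{O(1)}$. Indeed, for a polynomial $P$ of degree $O(R)$, the bound $\sup_{[-1,1]}|P|^2\le R^{O(1)}\int_{-1}^1|P|^2$ implies $\int_{-1}^1|P|^2\le R^{O(1)}\int_{-1}^1t^2|P|^2$.

Let $P_j(x)$ be the monic polynomial of degree $2j$ obtained, up to sign, by putting $t^2=-(x+\frac18)^2$ in the $j$-th Wilson polynomial. On the real axis, $|P_j(x)|$ increases with $|x+\frac18|$. Hence $|P_j(y)|\le\pi_j$ at the near poles, and $|P_j(y)|\ge\pi_j$ at the far poles.

*The weight at the poles.* Put $\Omega(y)=|ND_1/D_0'|(y)$ at a near pole and $\Omega(y)=|ND_1'/D_0|(y)$ at a far pole. In both cases, comparison of sums with integrals gives

$$\log\Omega(y)=\rho\int_{-R}^R\log|y-x|\,dx+(4-\rho)\int_{-Z}^Z\log|y-x|\,dx+O(\log R).$$

The main term increases with $|y|$. Let $\log\Omega_*$ be its value at $y=Z$.

By (4.1) and Stirling's formula, for $j=uR=O(R)$ one has, up to $O(\log R)$,

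$$\log h_j=(4u+2\sigma)R\log R+R\,\eta(u),\qquad \log(\Omega_*\pi_j^2/h_j)=R\,\phi(u).$$

Here $(\alpha_b)=(1,1,\frac14,\frac14)$ in cases A, B and $(\alpha_b)=(1,1,1,\frac14)$ in case C, $\sigma=\sum\alpha_b$, and

$$\eta(u)=\Lambda(u)+\Lambda(u+\sigma)-2\Lambda(2u+\sigma)+\sum_{b<c}\Lambda(u+\alpha_b+\alpha_c).$$

The function $\phi$ is given in cases A, B and in case C, respectively, by

$$\phi(u)=\Lambda(u+\tfrac52)+\Lambda(u+\tfrac12)-\Lambda(u)-\Lambda(u+2)+2\Lambda(\tfrac34)-2\Lambda(\tfrac54),$$

$$\phi(u)=\Lambda(u+\tfrac{13}4)+3\Lambda(u+\tfrac54)-\Lambda(u)-3\Lambda(u+2)+3\Lambda(\tfrac34)-3\Lambda(\tfrac54)+\Lambda(\tfrac12).$$

Both functions increase, because $(u+\frac52)(u+\frac12)>u(u+2)$ and $(u+\frac{13}4)(u+\frac54)^3>u(u+2)^3$. Moreover $\phi(k)>0$, its values being $0.36230\ldots$ and $0.15403\ldots$ respectively.

*The basis.* Put $j_0=\lfloor m/2\rfloor$. We take the polynomials

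$$x^\epsilon P_jD_1\quad(\epsilon\in\{0,1\},\ 2j+\epsilon<m),\qquad\qquad \frac{P_{j_0}D_1}{x-y}\quad(y\text{ far}).$$

Reducing modulo $D_1$ and evaluating at the far poles gives $\mathfrak d^2=\prod_{y\text{ far}}P_{j_0}(y)^2|D_1'(y)|$.

A polynomial of the first kind vanishes at the far poles. Its squared norm is at most

$$R^{O(1)}(h_j+\Omega_*\pi_j^2)\le R^{O(1)}h_j\,e^{R\phi(k)}.$$

For a polynomial of the second kind, the line, the near poles and the pole $y$ contribute in total at most

$$R^{O(1)}\big(h_{j_0}+\Omega_*\pi_{j_0}^2+\Omega(y)P_{j_0}(y)^2\big)\le R^{O(1)}\,\Omega(y)P_{j_0}(y)^2 .$$

The last step uses $\phi(k)>0$ and the monotonicity of $\Omega$ and $|P_{j_0}|$. Lemma 4.1 now gives

$$\log|\Delta|\le\sum_{y\text{ far}}\log\Big|\frac{N(y)}{D_0(y)}\Big|+2\sum_{j<j_0}\log h_j+2k\phi(k)R^2+O(R\log R).$$

The coefficient of $R^2\log R$ on the right is $3\rho+4k^2+4\sigma k=\kappa$. The coefficient of $R^2$ is

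$$8\rho J+2\int_0^k\eta+2k\phi(k),\tag{4.3}$$

where

$$J=\int_{1/4}^1\int_{-1/4}^{1/4}\log(y-x)\,dx\,dy=\Lambda_2(\tfrac54)-\Lambda_2(\tfrac34)-\Lambda_2(\tfrac12)=-0.220615\ldots$$

In cases A, B,

$$\int_0^{1/2}\eta=\Lambda_2(1)-\Lambda_2(2)+\Lambda_2(\tfrac52)+\Lambda_2(3)-\Lambda_2(\tfrac72)+4\Lambda_2(\tfrac74)-4\Lambda_2(\tfrac54)=-3.02198\ldots$$

In case C,

$$\int_0^{3/2}\eta=\Lambda_2(\tfrac32)+\Lambda_2(\tfrac{19}4)-\Lambda_2(\tfrac{25}4)+3\big(\Lambda_2(\tfrac72)-\Lambda_2(2)+\Lambda_2(\tfrac{11}4)-\Lambda_2(\tfrac54)\big)=-9.32064\ldots$$

Thus (4.3) is less than $-9.211$ in cases A, B, and less than $-23.473$ in case C.

*Proof in case D.* We take the polynomials $D/(x-y)$ for all poles $y$, together with $x^jD$ for $0\le j<n-K$. Then $\mathfrak d^2=\prod_y|D'(y)|$. The polynomials $x^jD$ are bounded in number, and their total contribution to the logarithm is $O(R\log R)$.

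Comparison with (4.2), all four parameters being $R+O(1)$, gives

$$\|D/(x-y)\|^2\le R^{O(1)}\max\big(|D'(y)|,h_0\big),\qquad \log h_0=K\log R+4R(\log2-2)+O(\log R).$$

With $\xi=y/R$ one has

$$\log|D'(y)|=K\log R+4R\big(\Lambda(1+\xi)+\Lambda(1-\xi)\big)+O(\log R),$$

and $\Lambda(1+\xi)+\Lambda(1-\xi)\ge\xi^2-2$. Lemma 4.1 therefore gives

$$\log|\Delta|\le16R^2\int_{-1}^1(\log2-\xi^2)_+\,d\xi+O(R\log R).$$

The coefficient of $R^2$ is $\frac{64}3(\log2)^{3/2}<12.312$. ∎

## 5. Proof of irrationality

All the places having been estimated, we can conclude.

**Theorem 5.1.** *(i) The numbers $1,\zeta_2(3),\zeta_2(5)$ are linearly independent over $\mathbb Q$.*

*(ii) Each of the numbers $\zeta_3(5)$, $\zeta_2(7)$ and $\zeta_5(3)$ is irrational.*

*Proof.* If one of these assertions fails, we are in one of the four cases of §2.2. For every large multiple $R$ of $4$, Proposition 2.2 provides a non-zero rational number $\Delta$. It satisfies

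$$\log|\Delta|=\sum_\ell v_\ell(\Delta)\log\ell .$$

We bound the left side by Proposition 4.2, and the right side by Corollaries 3.4 and 3.7. The terms $\kappa R^2\log R$ cancel. Dividing by $R^2$ and letting $R\to\infty$, we obtain

$$0\le\mathcal A+\gamma\kappa+s\nu\tau+\frac{(a+\rho)^2\tau^2}{32}+T+\mathcal P+\mathcal Q-G\nu.\tag{5.1}$$

The terms of (5.1), each rounded upwards, are as follows.

| | A | B | C | D |
|---|---|---|---|---|
| $\mathcal A$ | $-9.211$ | $-9.211$ | $-23.473$ | $12.312$ |
| $\gamma\kappa$ | $6.927$ | $6.927$ | $21.646$ | $0$ |
| $s\nu\tau$ | $20$ | $20$ | $52.5$ | $48$ |
| $(a+\rho)^2\tau^2/32$ | $2$ | $2$ | $3.125$ | $2$ |
| $T$ | $0$ | $0$ | $0$ | $11.091$ |
| $\mathcal P$ | $7$ | $4.188$ | $24.042$ | $44.167$ |
| $\mathcal Q$ | $6.25$ | $1.125$ | $3.521$ | $4$ |
| $-G\nu$ | $-33.271$ | $-26.366$ | $-83.177$ | $-128.755$ |
| **Sum** | $-0.305$ | $-1.337$ | $-1.816$ | $-7.185$ |

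Every sum is negative, which contradicts (5.1). ∎

## References

[Beu] F. Beukers, *Irrationality of some $p$-adic $L$-values*, Acta Math. Sin. (Engl. Ser.) 24 (2008), 663–686.

[Bha] M. Bhargava, *$P$-orderings and polynomial functions on arbitrary subsets of Dedekind rings*, J. reine angew. Math. 490 (1997), 101–127.

[Cal] F. Calegari, *Irrationality of certain $p$-adic periods for small $p$*, Int. Math. Res. Not. 2005, no. 20, 1235–1249.

[CDT] F. Calegari, V. Dimitrov, Y. Tang, *Arithmetic holonomy bounds and effective Diophantine approximation*, arXiv:2510.04156.

[Coh] H. Cohen, *Number Theory, Volume II: Analytic and Modern Tools*, Graduate Texts in Math. 240, Springer, 2007.

[Dav] M. Davidson, *The irrationality of $\zeta(5)$ and finite windows of odd zeta values*, arXiv:2612.06858.

[Fau] A. Fauzan, *$\zeta(5)$ is irrational*, preprint, September 2026.

[FLSZ] S. Fischler, L. Lai, J. Sprang, W. Zudilin, *Many more odd zeta values are irrational*, arXiv:2611.16156.

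[KLS] R. Koekoek, P. A. Lesky, R. F. Swarttouw, *Hypergeometric Orthogonal Polynomials and Their $q$-Analogues*, Springer, 2010.

[KP] M. Kawashima, A. Poëls, *A linear independence criterion for $p$-adic Hurwitz zeta values at odd integers*, arXiv:2610.15525.

[Lai] L. Lai, *On the irrationality of certain $2$-adic zeta values*, arXiv:2304.00816.

[LLS] L. Lai, C. Lupu, J. Sprang, *On the irrationality of certain $p$-adic zeta values*, arXiv:2505.23088.

[LSZ] L. Lai, J. Sprang, W. Zudilin, *A note on the irrationality of $\zeta_2(5)$*, arXiv:2505.05005.

[Rob] A. M. Robert, *A Course in $p$-adic Analysis*, Graduate Texts in Math. 198, Springer, 2000.

[Zud] W. Zudilin, *A determinantal approach to irrationality*, Constr. Approx. 45 (2017), 301–310.
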